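\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem*{theo}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cH}{\mathcal H}
\newcommand{\ba}{\boldsymbol\alpha}
\newcommand{\g}{\mathfrak g}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Density and lattices for colored Burau representations from a non-semisimple TQFT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Geer, Lauda, Patureau-Mirand and Sussan showed that the Burau representation coming from unrolled quantum $\mathfrak{sl}_2$ at a fourth root of unity has dense image when all strands carry one irrational color. We decide the density question for arbitrary real colors. On four or more strands, and away from the symplectic specialization, the image is either dense or a lattice. In real rank at least two we list the lattices. This extends the Deligne--Mostow classification to every signature and gives cocompact arithmetic monodromy groups of higher rank. The main tool is a positive answer to Nori's question for $\SU(p-1,r)\subset\SU(p,r)$ with $p,r\ge2$.
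\end{abstract}

\maketitle

\section{Introduction}

A system of anyons can approximate every gate exactly when its braiding operators generate a dense subgroup of the projective unitary group. In a non-semisimple TQFT the anyon types vary continuously and the invariant form may be indefinite. Density then becomes a question about a family of subgroups of the groups $\PU(p,r)=\mathrm{PSU}(p,r)$.

\subsection{Braiding at a fourth root of unity}
Unrolled quantum $\mathfrak{sl}_2$ at a fourth root of unity has a two-dimensional module $V_\alpha$ for each color $\alpha$. For $\ba=(\alpha_1,\dots,\alpha_n)\in\R^n$, the pure braid group $P_n$ acts on
\[
\cH_{n,k,\ba}=\Hom(V_{\alpha_1+\dots+\alpha_n+k},\,V_{\alpha_1}\otimes\dots\otimes V_{\alpha_n}).
\]
When all colors equal $\alpha$, the whole braid group $\Br_n$ acts. The main theorem of \cite{GLPS} states that its image is projectively dense if $k=\pm(n-3)$ and $\alpha$ is irrational. The proof uses the infinite order of the Jucys--Murphy braids and does not reach rational colors.

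We allow the colors to be unequal and to be rational. Write $\{x\}$ for the fractional part, and define the \emph{weights} $\mu=(\mu_1,\dots,\mu_{n+1})$ by
\begin{equation}\label{eq:weights}
\mu_j=\Big\{\frac{1-\alpha_j}2\Big\}\quad(j\le n),\qquad \mu_{n+1}=\{-\mu_1-\dots-\mu_n\},\qquad |\mu|=\sum_{j=1}^{n+1}\mu_j\in\Z.
\end{equation}
We call $\ba$ and $\mu$ \emph{admissible} if no weight is zero. This says that the $n+1$ modules above are simple. For $k=\pm(n-3)$ the invariant form is then non-degenerate, of signature $(p,r)=(n-|\mu|,|\mu|-1)$ up to order.

\subsection{Density and discreteness for the Burau representation}
For $k=n-3$ the action is the colored Burau, or Gassner, representation. Its image is the hypergeometric monodromy group of Deligne and Mostow \cite{DM}. In definite signature the finite images were found by Schwarz and his successors, see \cite{CW}. Freedman, Larsen and Wang \cite{FLW} proved density theorems for unitary braid representations at roots of unity. In signature $(p,1)$ the discrete images were classified by Knapp, Deligne, Mostow and Sauter \cite{Knapp,DM,Mos86,Mos88,Sauter}. There are $104$ of them with $p\ge2$.

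Less is known in higher rank. McMullen \cite{McM} studied finiteness and discreteness for equal colors at roots of unity, and asked when the image is arithmetic. Venkataramana \cite{Ven1,Ven2} proved arithmeticity at $d$-th roots of unity for more than $2d$ strands. The strongest criterion we know is due to Menet and Nguyen \cite{MN}, who also compute Zariski closures. These arithmeticity results need a proper subset of the weights with integral sum, which supplies unipotent elements. They therefore cannot produce cocompact lattices.

\subsection{Density for arbitrary colors}
Our main result is the following.

\begin{theo}[Theorem \ref{thm:main}]
Let $n\ge4$ and let $\ba$ be admissible, with not all $\alpha_j\in2\Z$. The image of $P_n$ in $\PU(\cH_{n,\pm(n-3),\ba})$ is either dense or a lattice. If $p,r\ge2$, it is a lattice exactly when, up to permuting the weights and replacing every $\mu_j$ by $1-\mu_j$, one of the following holds:
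\begin{enumerate}
\item[(a)] $4\mu\in\Z^{n+1}$ or $6\mu\in\Z^{n+1}$;
\item[(b)] $\mu_j=\{a_jx\}$ for all $j$, where $x\in\{\frac38,\frac3{10},\frac5{12}\}$ and the $a_j$ are positive integers whose sum is the denominator of $x$;
\item[(c)] $\mu=\frac1{14}(5,5,5,5,11,11)$ or $\mu=\frac1{18}(8,8,8,8,11,11)$.
\end{enumerate}
The lattices in \textup{(b)} and \textup{(c)} are cocompact.
\end{theo}

If all $\alpha_j\in2\Z$, the matrices are integral and the image is discrete. Together with the classical lists in rank at most one, the theorem thus decides density for all admissible colors. Proposition \ref{prop:tqft} transfers the answer to the other values of $k$.

For a single color the answer fits in a short table. Replacing $\alpha$ by $\pm\alpha+2m$ at most conjugates the matrices, so we may take $0<\alpha<1$.

\begin{theo}[Theorem \ref{thm:burau}]
Let $n\ge3$, $0<\alpha<1$ and $n(1-\alpha)\notin2\Z$. The image of $\Br_n$ in $\PU(\cH_{n,\pm(n-3),\alpha})$ is dense unless $(n,\alpha)=(3,\frac45)$, or $\alpha=2/l$ for an integer $l\ge3$ and $n\le n(l)$, where
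\begin{equation}\label{eq:table}
\begin{array}{c|cccccc}
l&3,4,6&12&5&8&7,9,10,18&\text{all others}\\ \hline
n(l)&\infty&11&9&7&4&3
\end{array}
\end{equation}
In every exceptional case the image is a lattice.
\end{theo}

We do not claim the discreteness of these examples as new; compare \cite{Mos86,McM}. What is new about them is the lattice property for $l=5,8,12$ in higher rank. For example, $\Br_{11}$ at $\alpha=\frac16$ maps onto a cocompact lattice in $\PU(6,4)$. The groups in (b) and (c) lie in discrete integral unitary groups, so they have finite index there. This answers McMullen's question for those weights.

\subsection{Lattices from fusion}
Fusing two strands gives a subgroup that preserves a hyperplane and acts on it by a smaller colored Burau representation. We pass from the hyperplane to the whole space with the following result.

\begin{theo}[Theorem \ref{thm:nori}]
Let $p,r\ge2$. A Zariski dense discrete subgroup of $\SU(p,r)$ that meets $\SU(p-1,r)$ in a lattice is a lattice.
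\end{theo}

Nori asked which pairs of groups have this property. Chatterji and Venkataramana \cite{CV} proved a superrigidity theorem when the smaller group has higher rank, and proved the lattice property for overgroups of $\mathrm{SL}_3(\Z)$ and similar non-uniform groups. The property fails for many pairs \cite{DGK}. Here the smaller lattice may be cocompact, of rank one, or non-arithmetic. We use Ratner's theorem in the manner familiar from the Oppenheim conjecture, together with the theorem of Oh and Benoist--Miquel on horospherical lattices.

\subsection{Organization}
Section \ref{sec:burau} sets up the colored Burau representation, and Section \ref{sec:unrolled} identifies it inside the TQFT. Section \ref{sec:nori} treats Nori's question. Sections \ref{sec:colors} and \ref{sec:single} prove the two density theorems, and Section \ref{sec:quantum} applies them to the qubit model of \cite{GLPS}. Appendix \ref{app:list} contains the arithmetic behind the list (a)--(c).

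\section{The colored Burau representation}\label{sec:burau}

The material in this section is classical, see \cite{DM,Ven2}. We give the formulas we need.

Let $n\ge3$, let $\mu$ be admissible, and put $t_j=e^{2\pi i\mu_j}$. Take a vector space with basis $h_1,\dots,h_n$. The generator $\sigma_j$ maps it to the corresponding space with $\mu_j$ and $\mu_{j+1}$ exchanged, by
\begin{equation}\label{eq:h}
h_j\mapsto(1-t_{j+1})h_j+t_{j+1}h_{j+1},\qquad h_{j+1}\mapsto h_j,
\end{equation}
and $h_l\mapsto h_l$ otherwise. Let $B_\mu$ be the span of the vectors $e_j=h_j-h_{j+1}$. Then
\begin{equation}\label{eq:e}
\sigma_je_{j-1}=e_{j-1}+t_{j+1}e_j,\qquad \sigma_je_j=-t_{j+1}e_j,\qquad \sigma_je_{j+1}=e_j+e_{j+1},
\end{equation}
and the other $e_l$ are fixed. Hence
\begin{equation}\label{eq:square}
\sigma_j^2e_{j-1}=e_{j-1}+t_j(1-t_{j+1})e_j,\quad \sigma_j^2e_j=t_jt_{j+1}e_j,\quad \sigma_j^2e_{j+1}=e_{j+1}+(1-t_j)e_j.
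\end{equation}

Put $c_j=\cot\pi\mu_j$, so that $t_j=(c_j+i)/(c_j-i)$. Substitution shows that the maps \eqref{eq:e} are isometries for the Hermitian forms, linear in the first variable, given by
\[
\ip{e_j}{e_j}=c_j+c_{j+1},\qquad \ip{e_j}{e_{j+1}}=-c_{j+1}-i,\qquad \ip{e_j}{e_l}=0\quad(|j-l|>1).
\]
In particular we may reorder $\mu_1,\dots,\mu_n$ freely.

Let $G_\mu\subset\mathrm U(B_\mu)$ be the image of $P_n$. Let $\Gamma_\mu\subset\PU(B_\mu)$ be its projective image, and put $G^1_\mu=G_\mu\cap\SU(B_\mu)$. The space $B_\mu$ is the first homology of the punctured disc with local monodromies $t_j$, and $\Gamma_\mu$ is the monodromy group of \cite{DM}.

Call a linear map $R$ a \emph{reflection} if $R-1$ has rank one. The standard generator $A_{jl}$ of $P_n$ is conjugate in $\Br_n$ to $\sigma_1^2$. It therefore acts as a reflection of determinant $t_jt_l$.

If $\mu_1+\mu_2\neq1$, the \emph{fusion} of the first two strands is $\mu'=(\{\mu_1+\mu_2\},\mu_3,\dots,\mu_{n+1})$.

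\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item If $\mu_1+\mu_2\ne1$, then $B_\mu=\C e_1\oplus e_1^\perp$, and $e_1^\perp$ is isometric to $B_{\mu'}$. A pure braid with its first strand doubled acts on $e_1^\perp$ as the original braid acts on $B_{\mu'}$.
\item The form on $B_\mu$ is non-degenerate, of signature $(n-|\mu|,|\mu|-1)$.
\item The group $G_\mu$ acts irreducibly.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put
\[
\hat h=\frac{(1-t_1)h_1+t_1(1-t_2)h_2}{1-t_1t_2},\qquad \hat e=\hat h-h_3=e_2+\frac{c_2-i}{c_1+c_2}\,e_1.
\]
Then $\hat e,e_3,\dots,e_{n-1}$ is a basis of $e_1^\perp$. Since $\ip{\hat e}{\hat e}=\cot\pi(\mu_1+\mu_2)+c_3$, its Gram matrix is that of $B_{\mu'}$. Define $\hat h$ in the same way wherever the doubled strand sits. Two applications of \eqref{eq:h} show that a crossing with the doubled strand is again given by \eqref{eq:h}, with basis vector $\hat h$ and parameter $t_1t_2$ for that strand.

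(2) Let $S_j=\mu_1+\dots+\mu_j$, and suppose first that none of $S_1,\dots,S_n$ is an integer. Repeated fusion diagonalizes the form, with entries
\[
\frac{\sin\pi S_{j+1}}{\sin\pi S_j\,\sin\pi\mu_{j+1}},\qquad 1\le j<n.
\]
So the determinant is $\sin\pi S_n/\prod_{j\le n}\sin\pi\mu_j$, and there are $\lfloor S_n\rfloor=|\mu|-1$ negative entries. Both statements extend to all admissible $\mu$ by continuity.

(3) The isometry $\sigma_j^2$ has $\operatorname{im}(\sigma_j^2-1)=\C e_j$, so its fixed space is $e_j^\perp$. By (2), a nonzero invariant subspace contains some $e_j$. By \eqref{eq:square} it contains them all.
\end{proof}

\begin{lemma}\label{lem:fusion}
Suppose $\Gamma_\mu$ is discrete. Then $\mu$ is rational, and $G^1_\mu$ is discrete and of finite index in $G_\mu$. If $\mu_1+\mu_2\ne1$, then $G_\mu^1$ contains a finite index subgroup of $G^1_{\mu'}\subset\SU(e_1^\perp)$. In particular $\Gamma_{\mu'}$ is discrete.
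\end{lemma}

\begin{proof}
If $t_jt_l\neq1$, then $A_{jl}$ is diagonalizable with eigenvalues $1$ and $t_jt_l$. So every $t_jt_l$ is a root of unity, and since $n\ge3$, so is every $t_j$. The determinant therefore takes finitely many values on $G_\mu$ and on $G_{\mu'}$. It follows that doubled braids act on $e_1$ through a character of finite order. Now apply Lemma \ref{lem:basic}(1).
\end{proof}

Suppose $\mu$ is rational, with least common denominator $d$. For a unit $u$ modulo $d$, put $u\mu=(\{u\mu_j\})_j$. The Galois automorphism $\zeta_d\mapsto\zeta_d^u$ carries $G_\mu\subset\mathrm{GL}_{n-1}(\Z[\zeta_d])$ onto $G_{u\mu}$. We call $\mu$ \emph{definite} if $|\mu|\in\{1,n\}$. By irreducibility the invariant form is unique up to a scalar, so $G_\mu$ is bounded exactly when $\mu$ is definite. Consider the condition
\begin{equation}\label{eq:G}
\mu\text{ is rational, and }u\mu\text{ is definite for every unit }u\not\equiv\pm1\pmod d.\tag{G}
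\end{equation}

\begin{lemma}\label{lem:galois}
If \eqref{eq:G} holds, then $\Gamma_\mu$ is discrete. If $\mu$ is rational and definite but some $u\mu$ is not definite, then $\Gamma_\mu$ is not discrete.
\end{lemma}

\begin{proof}
Only finitely many elements of $\Z[\zeta_d]$ have all their conjugates below a given bound. This gives the first claim. In the second case, discreteness would make $G_\mu$ finite, and then $G_{u\mu}$ would be bounded.
\end{proof}

\section{Unrolled $\mathfrak{sl}_2$}\label{sec:unrolled}

We use the conventions of \cite{GLPS}, with $q^x=e^{\pi ix/2}$ and $[x]=(q^x-q^{-x})/(q-q^{-1})$. Put $\lambda=\alpha+1$. The module $V_\alpha$ has a basis $v_0,v_1$ of $H$-weights $\lambda,\lambda-2$, with $Fv_0=v_1$, $Ev_1=[\lambda]v_0$ and $K=q^H$. The algebra satisfies $E^2=F^2=0$ and $\Delta E=1\otimes E+E\otimes K$. The braiding is the operator $q^{H\otimes H/2}(1+(q-q^{-1})E\otimes F)$ followed by the flip.

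The next statement is proved in \cite{GLPS} for one irrational color. The exterior algebra description goes back to Kauffman and Saleur \cite{KS}. We give a proof that covers rational colors.

\begin{proposition}\label{prop:tqft}
Let $\ba$ be admissible, with weights $\mu$. Then $\cH_{n,n-1-2m,\ba}\cong\Lambda^mB_\mu$, compatibly with braiding up to scalars. For $1\le m\le n-2$, the closure of the projective image of $P_n$ is $\Lambda^m(\overline{\Gamma_\mu})\cong\overline{\Gamma_\mu}$.
\end{proposition}

\begin{proof}
Identify the tensor having $v_1$ in positions $j_1<\dots<j_m$, and $v_0$ elsewhere, with $w_{j_1}\wedge\dots\wedge w_{j_m}\in\Lambda^m\C^n$. After division by $q^{\lambda_j\lambda_{j+1}/2}$, the braiding $\sigma_j$ fixes $v_0\otimes v_0$ and sends
\[
w_j\mapsto(1-q^{-2\lambda_j})w_j+q^{-\lambda_{j+1}}w_{j+1},\qquad w_{j+1}\mapsto q^{-\lambda_j}w_j.
\]
It multiplies $v_1\otimes v_1$ by $-q^{-\lambda_j-\lambda_{j+1}}$, which is the determinant of this block. So the action in degree $m$ is the $m$-th exterior power of the action in degree one.

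Up to the sign $(-1)^{m-1}$, the operator $E$ is contraction with the functional
\[
\partial w_j=[\lambda_j]\,q^{\lambda_{j+1}+\dots+\lambda_n}\neq0.
\]
Its kernel in degree $m$ is $\Lambda^m\ker\partial$. A morphism out of $V_\beta$ is a vector of weight $\beta+1$ killed by $E$, so this kernel is $\cH_{n,n-1-2m,\ba}$. Since $t_j=q^{-2\lambda_j}$, the basis $h_j=w_j/\partial w_j$ transforms by \eqref{eq:h}, and $\ker\partial=B_\mu$.

Finally, $\Lambda^m\colon\PGL(B_\mu)\to\PGL(\Lambda^mB_\mu)$ is a closed embedding for $1\le m\le n-2$.
\end{proof}

The values $k=\pm(n-3)$ give $B_\mu$ and, projectively, its dual. By Schur's lemma, any invariant Hermitian pairing on them is a multiple of ours. It therefore suffices to study $\Gamma_\mu$.

\section{Discrete subgroups of indefinite unitary groups}\label{sec:nori}

Hermitian spaces in this section are non-degenerate. For such a subspace $U\subset V$, we let $\SU(U)$ act trivially on $U^\perp$. A \emph{transvection} is a map $T_\xi^{\pm1}$, where $T_\xi v=v+i\ip v\xi\xi$ and $\xi\neq0$ is null. Zariski density refers to the real algebraic structure. Besides the Borel density theorem, we use four results.

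\begin{enumerate}
\item[(R)] Let $\Delta$ be a lattice in a connected Lie group, and let $L$ be a subgroup generated by unipotent one-parameter subgroups. Then $\overline{\Delta L}=\Delta M$ for a closed connected subgroup $M\supset L$ in which $\Delta\cap M$ is a lattice \cite{Ratner}.
\item[(A)] Let $N$ be a closed connected solvable normal subgroup of a Lie group $P$. For any discrete subgroup of $P$, the closure of its image in $P/N$ has solvable identity component (Auslander; see \cite[Theorem 8.24]{Rag}).
\item[(H)] In a simple real algebraic group of real rank at least two, a Zariski dense discrete subgroup that contains a lattice of the unipotent radical of a proper parabolic subgroup is a lattice \cite{Oh,BM}.
\item[(C)] A non-cocompact lattice in $\SU(r,1)$, $r\ge2$, contains a lattice of a maximal unipotent subgroup, and hence a transvection \cite{GR}.
\end{enumerate}

\begin{lemma}\label{lem:between}
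Let $\dim W\ge3$, let $e\in W$ be non-null, and put $U=e^\perp$. The only connected Lie subgroup strictly between $\SU(U)$ and $\SU(W)$ is the stabilizer of the line $\C e$.
\end{lemma}

\begin{proof}
As an $\mathfrak{su}(U)$-module, $\mathfrak{su}(W)=\mathfrak{su}(U)\oplus\mathfrak z\oplus U$. Here $\mathfrak z$ is the one-dimensional centralizer of $\mathfrak{su}(U)$, and $u\in U$ corresponds to the operator with $X_ue=u$ and $X_uv=-\ip vu e/\ip ee$ for $v\in U$. An intermediate subalgebra has the form $\mathfrak{su}(U)\oplus\mathfrak z'\oplus U'$, with $\mathfrak z'\subset\mathfrak z$ and $U'$ a real submodule of $U$.

Suppose $0\ne u\in U'$. Choose $Y\in\mathfrak{su}(U)$ for which the imaginary number $\ip{Yu}u$ is nonzero. Then $[X_{Yu},X_u]$ multiplies $e$ by $2\ip{Yu}u/\ip ee\ne0$, so $\mathfrak z'=\mathfrak z$. As $\mathfrak z$ acts on $U$ by the imaginary scalars, $U'$ is a complex submodule. Hence $U'=U$.
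\end{proof}

\begin{lemma}\label{lem:orbit}
In Lemma \ref{lem:between}, suppose that $U$ is indefinite, and let $\Delta$ be a lattice in $\SU(W)$.
\begin{enumerate}
\item If $\Delta\cap\SU(U)$ is not a lattice in $\SU(U)$, then $\theta e\in\overline{\Delta e}$ whenever $|\theta|=1$.
\item If $\Delta e$ is not dense in $\{v:\ip vv=\ip ee\}$, then the fixed space of $\Delta\cap\SU(U)$ is $\C e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply (R) with $L=\SU(U)$. Then $Me\subset\overline{\Delta e}$. In (1) we have $M\ne L$, so $M$ contains the stabilizer of $\C e$.

In (2) we have $M\neq\SU(W)$, so $M$ maps onto $\PU(U)$ with compact kernel. The image of $\Delta\cap M$ is a lattice, hence Zariski dense. The commutator subgroup of $\Delta\cap M$ therefore acts irreducibly on $U$, and it lies in $\SU(U)$.
\end{proof}

\begin{theorem}\label{thm:nori}
Let $V$ have signature $(p,r)$ with $p,r\ge2$, and let $a\in V$ be non-null. Let $\Gamma\subset\SU(V)$ be a discrete subgroup that does not preserve $\C a$ and that meets $\SU(a^\perp)$ in a lattice. Then $\Gamma$ is a lattice in $\SU(V)$. Moreover, $\Gamma$ is cocompact or contains a transvection.
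\end{theorem}

\begin{proof}
We use induction on $\dim V$. Rescale the form, exchanging $p$ and $r$ if necessary, so that $\ip aa=1$. By Borel density and Lemma \ref{lem:between}, $\Gamma$ is Zariski dense in $\SU(V)$.

For $b\in\Gamma a$, the group $\Gamma_b=\Gamma\cap\SU(b^\perp)$ is a lattice in $\SU(b^\perp)$. If $\xi$ is null and $\ip\xi b\ne0$, put
\[
\xi_b=\xi-\ip\xi b\,b\in b^\perp,\qquad \Pi_{\xi,b}=\C\xi+\C b.
\]
Then $\ip{\xi_b}{\xi_b}=-|\ip\xi b|^2$, and $\Pi_{\xi,b}^\perp$ has signature $(p-1,r-1)$. So Lemma \ref{lem:orbit} applies to $\Gamma_b$ and $\xi_b$.

Assume that $\Gamma$ is not cocompact. We must show that it is a lattice containing a transvection.

\medskip\noindent
\emph{Step 1. There is a nonempty $\Gamma$-invariant closed subset $X\subset V\setminus\{0\}$ that lies in a countable union of null lines.}

Suppose first that $\Gamma_a$ is cocompact. We take
\[
X=\{\xi\text{ null}:\ |\ip\xi b|\ge1\text{ for all }b\in\Gamma a\}.
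\]
This set is closed and invariant. To see that it is nonempty, choose an orthogonal splitting $V=V_+\oplus V_-$ into definite subspaces with $a\in V_+$. Let $\|\cdot\|$ be the associated Euclidean norm, and choose $e\in V_-$ with $\ip ee=-1$. Let $D_\tau\in\SU(V)$ multiply $a\pm e$ by $\exp(\pm\tau)$ and fix $\{a,e\}^\perp$.

The group $\SU(V_+)\times\SU(V_-)$ moves any $v$ with $\ip vv=1$ to some $D_\tau a$ with $\tau\ge0$. So each $g\in\SU(V)$ can be written $\kappa D_\tau h$, with $\kappa$ in this compact group and $h\in\SU(a^\perp)$. In each coset of $\SU(V)/\Gamma$, choose $g$ such that
\[
\|ga\|\le2\inf_{b\in\Gamma a}\|gb\|.
\]
This is possible because the infimum is at least $1$. After multiplying on the right by an element of $\Gamma_a$, we may also assume that $h$ lies in a fixed compact set.

Since $\Gamma$ is not cocompact, there is a sequence of such representatives with $\tau_j\to\infty$ and $h_j\to h$. They satisfy $\|D_{\tau_j}h_jb\|\ge\frac12\|D_{\tau_j}a\|$ for all $b\in\Gamma a$. The operators $\exp(-\tau)D_\tau$ converge to $v\mapsto\frac12\ip v{a-e}(a+e)$. In the limit we get $|\ip{hb}{a-e}|\ge\frac12$, so $2h^{-1}(a-e)\in X$.

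Now let $\xi\in X$ and $b\in\Gamma a$. Choose $b'\in\Gamma a\setminus\C b$. The indefinite space $b'^\perp$ is spanned by its null vectors, so it contains a null vector $\eta$ with $\ip\eta b=\ip\xi b$. The vectors $\eta_b$ and $\xi_b$ have the same Hermitian norm. But $\eta\notin X$, so $\eta_b\notin\overline{\Gamma_b\xi_b}$. By Lemma \ref{lem:orbit}(2), $\Pi_{\xi,b}$ is the fixed space of a subgroup of $\Gamma$, and hence of finitely many elements of $\Gamma$. There are only countably many such planes. Since $\Gamma a$ spans $V$, the line $\C\xi$ is the intersection of two of them. This completes Step 1 when $\Gamma_a$ is cocompact.

Suppose next that $\Gamma_a$ is not cocompact. It suffices to find a transvection in $\Gamma_a$, for then $X=\{\xi\ne0\text{ null}:T_\xi\in\Gamma\}$ has the required properties. If $p=2$, we use (C). Let $p\ge3$.

The set $\Gamma\cdot\SU(a^\perp)$ is closed (compare \cite[Theorem 1.13]{Rag}). Indeed, if $\gamma_jh_j$ converges, then the injectivity radius of $\Gamma_a\backslash\SU(a^\perp)$ is bounded below at the points $\Gamma_ah_j$. As the volume is finite, these points have a convergent subsequence. Thus $\Gamma a$ is closed and countable.

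By Zariski density, some $b\in\Gamma a$ has a non-null projection $w$ to $a^\perp$. The closure of $\Gamma_aw$ is countable, and $\{a,w\}^\perp$ is indefinite. By Lemma \ref{lem:orbit}(1), $\Gamma_a$ meets $\SU(\{a,w\}^\perp)$ in a lattice. By Borel density, $\Gamma_a$ does not preserve $\C w$. The inductive hypothesis, applied to $(a^\perp,w,\Gamma_a)$, now gives a transvection.

\medskip\noindent
\emph{Step 2. The stabilizer of a vector $\xi\in X$.}

Fix $\xi\in X$ and let $\mathcal B=\{b\in\Gamma a:\ip\xi b\ne0\}$. For $b\in\mathcal B$ put $L_b=\SU(\Pi_{\xi,b}^\perp)$. Then $\Gamma\cap L_b$ is a lattice in $L_b$. Otherwise, by Lemma \ref{lem:orbit}(1), $X$ would contain all the vectors $\ip\xi bb+\theta\xi_b$ with $|\theta|=1$, and these span uncountably many lines.

Let $P\subset\SU(V)$ be the stabilizer of the vector $\xi$, and let $U=\xi^\perp/\C\xi$. The natural map $\pi\colon P\to\SU(U)$ restricts to an isomorphism on each $L_b$. Its kernel $N$ is the unipotent radical of the stabilizer of $\C\xi$. It is a Heisenberg group, and the nontrivial elements of $[N,N]$ are transvections.

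By (A), the closure of $\pi(\Gamma\cap P)$ has solvable Lie algebra. That algebra is normalized by a lattice of $\SU(U)$, so it is an ideal, and hence zero. Thus $\pi(\Gamma\cap P)$ is discrete. Each of the lattices $\pi(\Gamma\cap L_b)$ therefore has finite index in it.

\medskip\noindent
\emph{Step 3. The group $\Gamma\cap N$ is a lattice in $N$.}

The group $P$ acts on the affine space $\{v:\ip v\xi=1\}/\C\xi$, with linear part $\pi$. The subgroup $N$ acts by translations, and this identifies $N/[N,N]$ with $U$. The subgroup $L_b$ fixes the point $x_b=b/\ip b\xi$. Let $Y\subset U$ be the real span of the translations coming from $\Gamma\cap N$. By Borel density, $Y$ is invariant under $\SU(U)$.

Take $b,b'\in\mathcal B$, and take $g$ in the lattice $\pi(\Gamma\cap L_b)\cap\pi(\Gamma\cap L_{b'})$. Its lifts to $L_b$ and $L_{b'}$ differ by the translation $(1-g)(x_b-x_{b'})$, which therefore lies in $Y$. By Borel density, the class of $x_b-x_{b'}$ in $U/Y$ is fixed by $\SU(U)$. Since $U$ is a semisimple real module without nonzero fixed vectors, $x_b-x_{b'}\in Y$.

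Suppose $Y\ne U$. Then there is $\eta\in\xi^\perp\setminus\C\xi$ such that $\operatorname{Re}\ip{x_b}\eta$ does not depend on $b\in\mathcal B$. After subtracting a multiple of $\xi$ from $\eta$, this constant is zero. The Hermitian form
\[
v\mapsto\operatorname{Re}\big(\ip v\eta\ip\xi v\big)
\]
then vanishes on $\Gamma a$. By Zariski density it vanishes on all positive vectors, and so on $V$. This is impossible, because $\xi$ and $\eta$ are independent.

So $Y=U$, and the discrete group $\Gamma\cap N$ lies in no proper connected subgroup of $N$. It is therefore a lattice in $N$ \cite[Chapter II]{Rag}. It is non-abelian, so it contains a transvection. By (H), $\Gamma$ is a lattice.
\end{proof}

\section{Unitary representations of the braid group: arbitrary colors}\label{sec:colors}

We first exclude proper closures of positive dimension. Arguments of this kind for reflection groups go back to Deligne and to Carlson and Toledo \cite{CT}.

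\begin{proposition}\label{prop:dichotomy}
Suppose $n\ge4$, or $n=3$ and $\mu_1=\mu_2=\mu_3$. Then $\Gamma_\mu$ is discrete or dense.
\end{proposition}

\begin{proof}
Assume that $\Gamma_\mu$ is not discrete. If $t_jt_l=\pm1$ for all $j<l\le n$, then all $t_j^4=1$, and $G_\mu\subset\mathrm{GL}_{n-1}(\Z[i])$ is discrete. So we may assume that $\lambda=t_1t_2\ne\pm1$.

We claim that $G_\mu$ does not permute the summands of any nontrivial direct sum decomposition of $B_\mu$. Suppose it does. The permutation action is transitive by irreducibility. Some generator $R$ moves a summand, and $R-1$ is injective on that summand, so the summands are lines. A reflection that moves one of these lines acts as a transposition and has determinant $-1$. Hence all reflections in $G_\mu$ with determinant different from $-1$ are diagonal, and they commute.

By \eqref{eq:square}, $\sigma_1^2$ and $\sigma_2^2$ do not commute, whatever the order of the strands. So for distinct $j,l,m\le n$, either $t_jt_l=-1$ or $t_lt_m=-1$. This gives $t_1t_j=t_2t_j=-1$ for $3\le j\le n$. For $n=3$ with equal colors, this contradicts $\lambda\neq-1$. For $n=4$ it gives $t_1t_2t_3t_4=1$, contradicting admissibility. For $n\ge5$ it gives $t_3t_4=t_4t_5=\lambda^{-1}\neq-1$, again a contradiction. The claim follows.

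Let $\g\subset\mathfrak{sl}(B_\mu)$ be the complexified Lie algebra of $\overline{\Gamma_\mu}$. It is nonzero, closed under adjoints, and normalized by $G_\mu$. The translates of a simple $\g$-submodule span $B_\mu$, and $G_\mu$ permutes the isotypic components. By the claim, $B_\mu$ is isotypic. It has no one-dimensional submodule, since otherwise $\g$ would consist of scalars.

The operator $\operatorname{Ad}\sigma_1^2$ has the distinct eigenvalues $1,\lambda,\lambda^{-1}$. So $\g=\g_0\oplus\g_+\oplus\g_-$, where $\g_0$ preserves $\C e_1$ and $e_1^\perp$, and
\[
\g_+\subset\Hom(e_1^\perp,\C e_1),\qquad \g_-\subset\Hom(\C e_1,e_1^\perp).
\]
The subspace $\C e_1+\g_-e_1$ is a submodule, so $\g_-\ne0$. Thus $\g$ contains an operator of rank one, which forces the isotypic module $B_\mu$ to be simple. Hence $\g_-=\Hom(\C e_1,e_1^\perp)$. This space and its adjoint generate $\mathfrak{sl}(B_\mu)$. Since $\PU(B_\mu)$ is connected, $\Gamma_\mu$ is dense.
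\end{proof}

The next proof starts from a theorem of Mostow \cite{Mos88}, also recalled in \cite[\S2.3]{YZ}: \emph{if $\mu$ is rational, $n\ge4$, $|\mu|=2$ and $\Gamma_\mu$ is discrete, then $\Gamma_\mu$ is a lattice.} By complex conjugation the same holds when $|\mu|=n-1$.

\begin{proposition}\label{prop:lattice}
Let $n\ge4$ and $\mu\ne(\frac12,\dots,\frac12)$. If $\Gamma_\mu$ is discrete, then it is a lattice. If in addition $p,r\geq 2$, then $G^1_\mu$ is cocompact or contains a transvection.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:fusion}, $\mu$ is rational. In definite signature the group is finite, and in rank one Mostow's theorem applies. Let $p,r\ge2$, so that $n\ge5$, and argue by induction on $n$.

We can fuse two strands so that $\mu'\neq(\frac12,\dots,\frac12)$. Indeed, not all of $\mu_1,\dots,\mu_n$ equal $\frac12$. If one of them does, fuse it with one that does not. If none does, fuse any two whose sum is not $1$.

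By Lemma \ref{lem:fusion} and induction, $G^1_\mu$ meets $\SU(e_1^\perp)$ in a lattice. Suppose that $G^1_\mu$ preserves $\C e_1$. The lattice preserves no other line, so $\C e_1$ is the only line preserved by $G^1_\mu$. As $G_\mu^1$ is normal in $G_\mu$, this line is $G_\mu$-invariant, contrary to Lemma \ref{lem:basic}(3). Theorem \ref{thm:nori} therefore applies.
\end{proof}

The following is the higher rank form of the arithmeticity criterion of \cite[\S12]{DM}.

\begin{proposition}\label{prop:rigid}
If $p,r\ge2$ and $\Gamma_\mu$ is a lattice, then \eqref{eq:G} holds.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:fusion}, $\mu$ is rational. Suppose that $u\mu$ is not definite. Galois conjugation gives a homomorphism $\Gamma_\mu\to\PU(B_{u\mu})$ into a noncompact simple adjoint group. The group $\Gamma_\mu$ is Zariski dense in $\PGL_{n-1}(\C)$, and so is its Galois conjugate. By Margulis superrigidity \cite{Margulis}, the homomorphism extends to an isomorphism $\PU(B_\mu)\to\PU(B_{u\mu})$.

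After complexification, this isomorphism is a conjugation, possibly composed with inverse transpose. So the representation of $P_n$ on $B_{u\mu}$ is isomorphic to $B_\mu\otimes\chi$ or $B_\mu^*\otimes\chi$, for some character $\chi$. On each of $B_{u\mu}$, $B_\mu$ and $B_\mu^*$, the generator $A_{jl}$ fixes a hyperplane. Since the dimension is at least $3$, this forces $\chi=1$.

Consequently $\zeta_d\mapsto\zeta_d^u$ acts on the traces of $G_\mu$ as the identity or as complex conjugation. The trace of $A_{jl}$ is $n-2+t_jt_l$. By \eqref{eq:e}, $(\sigma_1\sigma_2\sigma_1)^2$ acts by $t_1t_2t_3$ on $\C e_1+\C e_2$ and trivially on the quotient, so its trace is $n-3+2t_1t_2t_3$. The traces therefore generate $\Q(t_1,\dots,t_n)=\Q(\zeta_d)$, and $u\equiv\pm1\pmod d$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $n\ge4$ and let $\mu\ne(\frac12,\dots,\frac12)$ be admissible. Then $\Gamma_\mu$ is dense or a lattice. If $p,r\ge2$, the following are equivalent:
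\begin{enumerate}
\item $\Gamma_\mu$ is not dense;
\item $\mu$ satisfies \eqref{eq:G};
\item $\mu$ is in the list \textup{(a)--(c)} of the introduction.
\end{enumerate}
In cases \textup{(b)} and \textup{(c)} the lattice is cocompact.
\end{theorem}

\begin{proof}
The first assertion follows from Propositions \ref{prop:dichotomy} and \ref{prop:lattice}. Proposition \ref{prop:rigid} and Lemma \ref{lem:galois} then show that (1) and (2) are equivalent. The equivalence of (2) and (3) is Proposition \ref{prop:list} below. In cases (b) and (c) some Galois conjugate of $G_\mu$ is bounded, so $G_\mu$ contains no transvection. By Proposition \ref{prop:lattice}, the lattice is cocompact.
\end{proof}

\section{Unitary representations of the braid group: a single color}\label{sec:single}

We need two classical facts about three strands.
\begin{itemize}
\item If $n=3$ and $|\mu|=2$, consider the hyperbolic triangle with angles $\pi|1-\mu_j-\mu_l|$, for $j<l\le3$. The group $\Gamma_\mu$ is generated by the rotations about its vertices through twice these angles \cite[\S14]{DM}.
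\item Suppose the angles are $\pi y,\pi z,\pi z$ with $y,z>0$. By Knapp's classification (\cite{Knapp}, \cite[\S3]{Mos88}), the group can be discrete only if $1/z\in\Z$, or if $y=z$ and $2/z\in\Z$. In the latter case it has finite index in a $(2,3,2/z)$ triangle group.
\end{itemize}

\begin{theorem}\label{thm:burau}
Let $n\ge3$, $0<\alpha<1$ and $n(1-\alpha)\notin2\Z$. The image of $\Br_n$ in $\PU(\cH_{n,\pm(n-3),\alpha})$ is a lattice if $(n,\alpha)=(3,\frac45)$, or if $\alpha=2/l$ and $n\le n(l)$ as in \eqref{eq:table}. Otherwise it is dense.
\end{theorem}

\begin{proof}
Put $x=(1-\alpha)/2$, so that $\mu=(x,\dots,x,\{-nx\})$. Since $P_n$ has finite index in $\Br_n$, we may work with $\Gamma_\mu$. By Propositions \ref{prop:dichotomy} and \ref{prop:lattice} and the facts above, it suffices to decide when $\Gamma_\mu$ is discrete. It is always discrete for $x=\frac16,\frac14,\frac13$, that is, for $l=3,4,6$. We exclude these values from now on.

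Discreteness for $n$ strands implies discreteness for every admissible $n'$ with $3\le n'<n$. Indeed, $P_{n'}$ acts trivially on the orthogonal complement of $e_1,\dots,e_{n'-1}$.

\emph{Three strands.} If $x>\frac13$, the triangle is equilateral with angle $\pi\alpha$. The group is discrete exactly when $\alpha=2/l$, with $l\ge7$.

If $x<\frac13$, a discrete image of $\Br_3$ is a finite subgroup of $\mathrm{SO}(3)$. It is generated by two rotations about different axes, each having the order of $-e^{2\pi ix}$. That order must be at most $5$, which leaves $x=\frac1{10}$ and $x=\frac3{10}$. Both satisfy \eqref{eq:G}. They correspond to $\alpha=\frac45$ and $l=5$.

\emph{Four strands.} For $x=\frac1{10}$, the tuple $\frac1{10}(1,1,1,1,6)$ is definite and its multiple by $3$ is not. By Lemma \ref{lem:galois}, the group is not discrete.

For $x=\frac12-\frac1l$ with $l\ge7$, fuse two strands. The resulting triangle has $y=\frac2l$ and $z=\frac{l-6}{2l}$. It is equilateral only for $l=10$, where $z=\frac15$. So discreteness requires that $l-6$ divide $2l$, which means $l\in\{7,8,9,10,12,18\}$.

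\emph{The values $l=5,8,10,12$.} Here $x=\frac3{10},\frac38,\frac25,\frac5{12}$ respectively. Let $d$ be the denominator, so $\varphi(d)=4$. For $n<d$ the conjugate $\frac1d(1,\dots,1,d-n)$ is definite, so \eqref{eq:G} holds. The value $n=d$ is not admissible. For $n=d+1$ we have $p,r\ge2$, and a proper subset of the weights has integral sum. This cannot happen in (b), and the denominator excludes (a) and (c). By Theorem \ref{thm:main}, the group is dense.

\emph{The values $l=7,9,18$.} For $n=4$ the tuples are
\[
\tfrac1{14}(5,5,5,5,8),\qquad\tfrac1{18}(7,7,7,7,8),\qquad\tfrac19(4,4,4,4,2).
\]
The first and third satisfy \eqref{eq:G}. The second is one of the non-arithmetic lattices of \cite{Mos86}.

Let $n=5$. For $l=7$ and $l=9$, fusing three strands gives the definite tuples $\frac1{14}(1,5,5,3)$ and $\frac1{18}(3,7,7,1)$. Their multiples by $5$ and by $7$ respectively are not definite. By Lemmas \ref{lem:fusion} and \ref{lem:galois}, the groups are not discrete. For $l=18$, the tuple $\frac19(4,4,4,4,4,7)$ has signature $(2,2)$ and is not in the list (a)--(c).
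\end{proof}

\section{Perspectives on quantum computation}\label{sec:quantum}

The qubit of \cite{GLPS} is $\cH_{3,0,\alpha}$ with $\frac13<\alpha<\frac53$. For $\alpha\ne1$, Theorem \ref{thm:burau} shows that braiding is universal on it except at the eight values
\[
\alpha=\tfrac25,\ \tfrac12,\ \tfrac23,\ \tfrac45,\ \tfrac65,\ \tfrac43,\ \tfrac32,\ \tfrac85.
\]
Suppose that $\alpha$ is none of these and that $e^{\pi i\alpha}$ is algebraic. In a suitable orthonormal basis, the generators rescaled to lie in $\SU(2)$ have algebraic entries. A dense subgroup with such generators has a spectral gap \cite{BG}. By \cite{HRC}, every gate is then within $\varepsilon$ of a braid of length $O(\log\frac1\varepsilon)$. This is the efficiency conjectured in \cite{GLPS}. It holds in particular at $\alpha=\frac35$, near which the numerical searches of that paper performed well. We do not address the conjecture when $e^{\pi i\alpha}$ is transcendental.

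\appendix
\section{Weights with definite Galois conjugates}\label{app:list}

\begin{proposition}\label{prop:list}
Let $\mu$ be admissible, with $N=n+1\ge6$ entries. Then \eqref{eq:G} holds if and only if $\mu$ is in the list \textup{(a)--(c)}.
\end{proposition}

\begin{proof}
Condition \eqref{eq:G} is vacuous for $d\in\{2,3,4,6\}$, which is case (a).

Suppose $\varphi(d)=4$. Then \eqref{eq:G} says that $u\mu=\frac1d(a_1,\dots,a_N)$ with $\sum a_j=d$, for some $u\not\equiv\pm1$. This excludes $d=5$. For $d=8,10,12$ it is case (b).

The tuples in (c) satisfy \eqref{eq:G}. Up to sign, their other conjugates are
\[
\tfrac1{14}(1,1,1,1,5,5),\ \ \tfrac1{14}(3,3,3,3,1,1)\qquad\text{and}\qquad\tfrac1{18}(4,4,4,4,1,1),\ \ \tfrac1{18}(2,2,2,2,5,5).
\]

It remains to show that \eqref{eq:G} with $g=\varphi(d)/2\ge3$ implies (c). From each pair of units $\pm u\not\equiv\pm1$, choose the one with $|u\mu|=1$. Call the resulting set $\mathcal U$; it has $g-1$ elements. Let $\|x\|$ be the distance from $x$ to $\Z$. For nonzero $x\in\frac1d\Z/\Z$ put
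\[
f(x)=\sum_{u\in\mathcal U}\big(\{ux\}-\tfrac16\big),\qquad f_0(x)=\sum_{u\in\mathcal U}\big(\|ux\|-\tfrac16\big).
\]
Then $f(x)\ge f_0(x)$, with equality exactly when $\{ux\}\le\frac12$ for all $u\in\mathcal U$. Moreover
\begin{equation}\label{eq:sum}
\sum_jf(\mu_j)=(g-1)\big(1-\tfrac N6\big)\le0.
\end{equation}

We determine when $f_0(x)\le0$. Let $m$ be the order of $x$. For $m=2,3,4$ we have $f_0(x)>0$, and for $m=6$ we have $f_0(x)=0$. Otherwise $h=\varphi(m)/2\ge2$ divides $g$, and
\[
f_0(x)=\frac gh\,C_m-\Big(\|x\|-\frac16\Big),\qquad C_m=\sum_{\substack{0<j<m/2\\(j,m)=1}}\Big(\frac jm-\frac16\Big).
\]
The sum of $\|j/m\|$ over all residues $j$ is $\frac m4$ for even $m$, and $\frac m4-\frac1{4m}$ for odd $m$. By M\"obius inversion, the sum over units differs from $\varphi(m)/4$ by $\frac c{4m}\prod_{\ell\mid m}(\ell-1)$ in absolute value. Here $\ell$ runs over primes, and $c=1,2,0$ according as $m$ is odd, twice an odd number, or divisible by $4$. This error is at most $\frac14$, so $C_m\ge\frac h{12}-\frac18>0$. For $h\ge6$ we get $C_m>\frac13$, and hence $f_0(x)>0$.

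For $2\le h\le5$, the minimum of $f_0$ occurs at the largest $\|x\|$ and the smallest possible $g$. That value of $g$ is $4$ if $h=2$, and $h$ otherwise. The minima are as follows.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccc|cccc|ccccc|cc}
m&5&8&10&12&7&9&14&18&15&16&20&24&30&11&22\\ \hline
\min f_0&\frac3{10}&\frac18&0&\frac1{12}&\frac2{21}&0&-\frac1{21}&0&-\frac1{30}&\frac1{16}&\frac1{20}&\frac1{24}&\frac2{15}&\frac8{33}&\frac2{33}
\end{array}
\]
Any smaller $\|x\|$ or larger $g$ gives a positive value, since $C_{14}=\frac17$ and $C_{15}=\frac4{15}$. Thus $f_0(x)\le0$ only in these cases:
\[
x=\pm\tfrac16;\qquad g=3,\ \ x\in\{\pm\tfrac49,\pm\tfrac7{18},\pm\tfrac5{14}\};\qquad g=4,\ \ x\in\{\pm\tfrac3{10},\pm\tfrac7{15}\}.
\]
Not every weight has order $6$. So \eqref{eq:sum} gives $d\in\{9,14,15,18,20,30\}$. When $d$ is odd, we represent units by odd integers.

\emph{The case $d=20$.} Every $f(\mu_j)$ is non-negative, so every $f(\mu_j)$ is zero. Then all weights have order $10$, a contradiction.

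\emph{The cases $d=9,18$.} Again every $f(\mu_j)$ is non-negative. So $N=6$, $f(\mu_j)=f_0(\mu_j)=0$, and $18\mu_j\equiv\pm3,\pm8$ or $\pm11$. Multiplication by $5$ and $7$ modulo $18$ sends
\[
3\mapsto(-3,3),\qquad8\mapsto(4,2),\qquad11\mapsto(1,5).
\]
The equalities $f=f_0$ force all weights to have the same pattern of signs. Since $d\ne6$, up to an overall sign every $18\mu_j$ is $8$ or $11$, and $\mathcal U=\{5,7\}$. The equation $|5\mu|=1$ shows that $8$ occurs four times. This is the second tuple in (c).

\emph{The case $d=14$.} We can label the two conjugates from $\mathcal U$ as $\frac1{14}(a_j)$ and $\frac1{14}(a_j')$, where $a'\equiv3a$ or $a'\equiv-3a\pmod{14}$. Then $\sum(a_j+a_j')=28$.

If $a'\equiv-3a$, every $a_j+a'_j$ is at least $6$, which is impossible. If $a'\equiv3a$, then $a_j+a_j'$ equals $4,6,8$ for $a_j=1,5,2$ respectively, and is at least $10$ otherwise. So $a$ consists of seven $1$'s, or five $1$'s and a $2$, or four $1$'s and two $5$'s. Only the last has sum $14$. Then $14\mu\equiv\pm5a$, which gives the first tuple in (c).

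\emph{The cases $d=15,30$.} The integers $30f(\mu_j)$ are at least $-1$, and their sum is $90-15N$. Hence $N=6$, their sum is zero, and each is at most $5$. Multiplication by $7,11,13$ modulo $30$ sends
\[
5\mapsto(5,-5,5),\qquad9\mapsto(3,9,-3),\qquad14\mapsto(8,4,2).
\]
If no $f(\mu_j)$ is negative, they all vanish. Then $30\mu_j\equiv\pm5$ or $\pm9$, with a common pattern of signs. (The residues $\pm14$ cannot occur, since for them $30f$ is either $-1$ or at least $13$.) This forces $d=6$ or $d=10$, a contradiction.

Otherwise, up to an overall sign, some $30\mu_j$ equals $14$ and $\mathcal U=\{7,11,13\}$. Then $30f(y/30)\equiv y-15\pmod{30}$, so every $30\mu_j$ lies between $14$ and $20$. For $y=15,\dots,20$ the values of $30f(y/30)$ are $30,61,32,33,34,35$, all too large. So every weight is $\frac{14}{30}$, and the sum in \eqref{eq:sum} is negative. This contradicts $N=6$.
\end{proof}

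\end{document}
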